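\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newcommand{\subsectionnotoc}[1]{%
  \par\addvspace{.5\baselineskip}\noindent{\normalfont\bfseries #1.}\enspace\ignorespaces}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ii}{\sqrt{-1}}
\newcommand{\pp}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}

\title{On Type I singularities of pluriclosed flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
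We prove the maximal existence conjecture of Streets and Tian for Type I singularities of pluriclosed flow, on compact complex manifolds of any dimension and with no K\"ahler assumption. Such a singularity occurs only when the Aeppli class reaches the boundary of the positive cone. Moreover, it shrinks to a point a compact analytic subvariety of positive dimension, on which the limiting class vanishes.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected complex manifold of dimension $n$, and let $\omega_0$ be a pluriclosed metric, that is, a Hermitian metric with $\partial\pp\omega_0=0$. The pluriclosed flow \cite{ST10} starting from $\omega_0$ is
\begin{equation}\label{eq:flow}
 \partial_t\omega_t=-\rho_B^{1,1}(\omega_t),
\end{equation}
where $\rho_B$ is the Bismut Ricci form. Its Aeppli class is $[\omega_t]=[\omega_0]-tc_1(M)$, so the maximal existence time $T$ is at most
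\[
 \tau^*=\sup\{t:\ [\omega_0]-tc_1(M)\text{ contains a pluriclosed metric}\}.
\]
Streets and Tian conjectured that $T=\tau^*$ \cite[Conjecture 5.2]{ST13}. This is the central analytic question in the geometrization program of \cite{St20}. The expected limits of the flow include steady solitons, whose classification on compact surfaces was begun in \cite{St19} and recently finished by Zhang and Zhou \cite{ZZ26}. The conjecture says that, on the way to its limit, the flow meets no singularity that cohomology cannot see.

For K\"ahler initial data the conjecture is the theorem of Tian and Zhang \cite{TZ06}. Streets \cite{St26} has just proved it for all pluriclosed initial data on K\"ahler manifolds. It is also known for manifolds with a metric of nonpositive bisectional curvature \cite{St16}, for Bismut-flat manifolds (in a fixed torsion class) and minimal non-K\"ahler surfaces of nonnegative Kodaira dimension \cite{GJS23}, for Oeljeklaus--Toma manifolds \cite{SW25}, and for nilmanifolds and some other fibrations \cite{FSV26}. Each of these proofs uses a special structure on $M$. Here we assume nothing about $M$. We consider instead the singularities that form at the natural parabolic rate: the flow has a \emph{Type I singularity} if $T<\infty$ and
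\begin{equation}\label{eq:typeI}
 \sup_{M\times[0,T)}(T-t)\,|\Rm(g_t)|<\infty .
\end{equation}

Our first result confirms the conjecture for all of them.

\begin{theorem}\label{thm:time}
If a pluriclosed flow on a compact complex manifold has a Type I singularity at time $T$, then $T=\tau^*$.
\end{theorem}

The general extension criteria of \cite{ST13,St16}, such as an integrable bound for $\rho_B^{1,1}$ or a lower bound for the metric, fail at every singularity. Condition \eqref{eq:typeI} does hold at genuine singularities, so the proof has to detect the difference between $T<\tau^*$ and $T=\tau^*$.

The second result explains how it does so. Let $d_t$ be the distance function of $g_t$, and for $x\in M$ put
\[
 Z_x=\{y\in M:\ d_t(x,y)\to0\text{ as }t\to T\}.
\]
Call an irreducible compact analytic subvariety $V\subset M$ of positive dimension \emph{null} if the pullback of $[\omega_0]-Tc_1(M)$ to a resolution of $V$ is zero in Aeppli cohomology. We allow $V=M$.

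\begin{theorem}\label{thm:structure}
Suppose the flow has a Type I singularity at time $T$. Then each $Z_x$ is compact and connected, its $d_t$-diameter is at most $C\sqrt{T-t}$, and the following hold.
\begin{enumerate}
\item The flow converges smoothly to a Hermitian metric near $x$ if and only if $Z_x=\{x\}$.
\item If $Z_x\ne\{x\}$, then either $Z_x$ contains a null rational curve, or $Z_x$ is an analytic subset of $M$ all of whose irreducible components are null.
\end{enumerate}
\end{theorem}

A non-K\"ahler manifold need not have any proper subvariety of positive dimension, so producing $V$ is the main point. The closest earlier result is that of Collins and Tosatti \cite{CT15}. For the K\"ahler--Ricci flow, with no curvature assumption, they show that the singular set is the union of the subvarieties whose volume tends to zero. Their proof uses K\"ahler currents and the Monge--Amp\`ere equation, neither of which is available here. Theorem \ref{thm:structure} also gives an obstruction that does not involve the initial metric.

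\begin{corollary}\label{cor:c1}
If some pluriclosed flow on $M$ has a Type I singularity, then $M$ contains an irreducible subvariety $V$ of dimension $k>0$ with $\int_Vc_1(M)^k>0$.
\end{corollary}

We do not prove the whole conjecture. Singularities before $\tau^*$ that violate \eqref{eq:typeI} are not excluded, and our argument does not apply to them.

\medskip

Here is the idea of the proof. Type I singularities of Ricci flow are studied through shrinking solitons \cite{Na10,EMT11}. That route depends on Perelman's monotone quantities, and in the presence of torsion the evolution of the entropy has a term of the wrong sign. We use neither solitons nor a noncollapsing estimate. The key observation is that the balls around $x$ of radius $C\sqrt{T-t}$ are \emph{nested} as subsets of $M$, and shrink to the same set $Z_x$ for every large $C$. Each of them is covered by a bounded number of holomorphic charts. If the charts converge as maps into $M$, then the limit attains its entire image $Z_x$ on a compact set, and Kuhlmann's theorem shows that $Z_x$ is analytic. If they do not converge, an energy bound along a conjugate heat flow produces a rational curve. In both cases a length--area estimate shows that the limiting class vanishes on the subvariety.

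\subsectionnotoc{Notation and Conventions}
\begin{itemize}
\item We rescale so that $T=1$, and write $\tau=\tau_t=1-t$. Positive constants $C,c$ may depend on the solution but not on $t$.
\item $c_1(M)$ is the class of the Chern--Ricci form. Put $\kappa=\ddb\log\det g_0$ and $Y_t=\log(\omega_t^n/\omega_0^n)$. The limiting class is then $[\omega_0+\kappa]$.
\item $H$ is the Bismut torsion and $\mathsf T$ is the Chern torsion. The Lee form is $\theta=\vartheta+\bar\vartheta$, where $\partial\omega^{n-1}=\vartheta\wedge\omega^{n-1}$.
\item For a $(1,0)$-form $a$ we put $\D a=\ii\partial\bar a-\ii\pp a$. These are exactly the real $(1,1)$-forms that vanish in Aeppli cohomology.
\item $\Delta=\tr_{\omega_t}\ddb$ and $\Box=\partial_t-\Delta$. Norms are taken with respect to $g_t$ unless indicated, and $B_t(x,r)$ is a $g_t$-ball.
\item $\B_r$ is the Euclidean ball of radius $r$, and $\omega_E$ is the Euclidean K\"ahler form.
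\end{itemize}

\section{Preliminaries}

\subsection{Pluriclosed flow}
In the notation above, the flow satisfies
\begin{equation}\label{eq:evol}
 \partial_t\omega=\kappa+\ddb Y-\D\vartheta,\qquad
 \Box Y=\tr_\omega\kappa+|\mathsf T|^2;
\end{equation}
see \cite[Section 3 and Lemma 6.1]{St16}. The Riemannian metric evolves by
\begin{equation}\label{eq:grf}
 \partial_tg=-\Ric+\tfrac14H^2-\tfrac12\mathcal L_{\theta^\#}g,\qquad H^2\ge0,
\end{equation}
and modulo the diffeomorphisms generated by $\frac12\theta^\#$, the pair $(g,H)$ is a generalized Ricci flow \cite[Theorem 6.5]{ST13}. We need the local regularity theory of Streets and Jordan--Streets.

\begin{theorem}[\cite{St16,JS20}]\label{thm:reg}
Let $\mathcal U$ be a coordinate ball that is relatively compact in a larger one. There is a smooth family of $(2,0)$-forms $\beta_t$ on $\overline{\mathcal U}$, with $\partial_t\beta=-\rho_B^{2,0}$, such that
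\[
 U=\sum_j\bigl(g_{j\bar j}+g^{j\bar j}+g^{k\bar l}\beta_{jk}\overline{\beta_{jl}}\bigr)
\]
satisfies $\Box U\le0$. If $U$ is bounded on $\mathcal U'\times[t_0,1)$ for an open set $\mathcal U'\subset\mathcal U$, then $\omega_t$ converges in $C^\infty_{\rm loc}(\mathcal U')$ to a Hermitian metric as $t\to1$.
\end{theorem}

Here $\beta$ is a local torsion potential and $U$ is the trace of the generalized metric. The statement combines the trace inequality of \cite{JS20}, for a constant background, with the local estimate \cite[Theorem 1.2]{JS20}.

The following computation is familiar from Hermitian-symplectic geometry; compare \cite[Section 2.1]{St26}.

\begin{lemma}\label{lem:volume}
Let $X$ be a compact complex manifold of dimension $k$, and let $\gamma$ be a closed real $(1,1)$-form on $X$. If $\eta=\gamma+\D a\ge0$, then $\int_X\gamma^k\ge\int_X\eta^k$.
\end{lemma}

\begin{proof}
Put $\sigma=-\ii\partial a$. Then $\eta+\sigma+\bar\sigma=\gamma+d(\ii\bar a-\ii a)$, so
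\[
 \int_X\gamma^k=\sum_{j\ge0}\frac{k!}{(j!)^2(k-2j)!}\int_X\eta^{k-2j}\wedge\sigma^j\wedge\bar\sigma^j .
\]
Every term on the right is nonnegative.
\end{proof}

\subsection{Type I solutions}
From now on we assume \eqref{eq:typeI}. Along generalized Ricci flow, the reaction terms in the evolution of $|H|^2$ are at most $C|\Rm||H|^2-c|H|^4$. The maximum principle gives $|H|^2\le C/\tau$, and the smoothing estimates then give
\begin{equation}\label{eq:shi}
 |\nabla^k\Rm|+|\nabla^{k+1}H|\le C_k\tau^{-1-k/2}\qquad(k\ge0);
\end{equation}
see \cite[Chapter 5]{GFS21}. The complex structure $J$ is Bismut-parallel, so its covariant derivatives obey the corresponding scale-invariant bounds. In particular
\begin{equation}\label{eq:basic}
 |\rho_B|+|\partial_tY|+|\mathsf T|^2+|\vartheta|^2+|\nabla\vartheta|\le C\tau^{-1}.
\end{equation}
Integrating in time,
\begin{equation}\label{eq:poly}
 \tau^C\omega_0\le\omega_t\le\tau^{-C}\omega_0,\qquad |Y_t|\le C\log(1/\tau),
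\end{equation}
and the metrics $g_s$ with $\tau_t/4\le\tau_s\le\tau_t$ are uniformly equivalent.

We have no lower bound for the injectivity radius, so we use charts that need not be injective, as in \cite{TY90}.

\begin{lemma}\label{lem:charts}
For every $y\in M$ and $t<1$ there is a local biholomorphism $\psi=\psi_{y,t}:\B_3\to M$ with $\psi(0)=y$ such that:
\begin{enumerate}
\item $c\tau\omega_E\le\psi^*\omega_t\le C\tau\omega_E$;
\item $B_t(y,c\sqrt\tau)\subset\psi(\B_{1/2})$ and $\psi(\B_3)\subset B_t(y,C\sqrt\tau)$;
\item each $z\in M$ has at most $C\tau^n/\Vol B_t(z,c\sqrt\tau)$ preimages in $\B_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The exponential map of $\tau^{-1}g_t$ at $y$ is a local diffeomorphism on a ball of definite radius. By \eqref{eq:shi}, on a smaller such ball the pulled-back metric is uniformly equivalent to the Euclidean one, and both it and the pulled-back complex structure are bounded in every $C^k$. The Newlander--Nirenberg theorem gives holomorphic coordinates on a ball of definite radius, with bounded differential and inverse. A dilation of these coordinates gives $\psi$ and (1).

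By (1), a path of $g_t$-length less than $c\sqrt\tau$ can be lifted through $\psi$, starting at any preimage in $\B_2$ of its initial point, to a path of Euclidean length less than $1/2$. Together with (1), this proves (2). If $z$ has $N$ preimages in $\B_2$, uniqueness of lifts shows that every point of $B_t(z,c\sqrt\tau)$ has at least $N$ preimages in $\B_3$. Hence $N\Vol B_t(z,c\sqrt\tau)\le C\tau^n$. This counting argument goes back to \cite{CGT82}.
\end{proof}

The next lemma is the distance estimate of Hamilton \cite[Section 17]{Ha95} and Perelman \cite[Lemma 8.3]{Pe02}. What matters for us is that it holds in the gauge in which $J$ is fixed.

\begin{lemma}\label{lem:distance}
There is a constant $C_0>0$ such that $d_t(x,y)-C_0\sqrt\tau$ is nondecreasing in $t$ for all $x,y\in M$. There is also a constant $C_1\ge1$ such that, for every $x$, the function
\[
 b=\sqrt{d_t(x,\cdot)^2+\tau}-C_1\sqrt\tau
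\]
satisfies
\begin{equation}\label{eq:b}
 d_t(x,\cdot)-C_1\sqrt\tau\le b\le d_t(x,\cdot),\qquad|\partial b|\le1,\qquad\Box b\ge0 .
\end{equation}
The last inequality holds in the barrier sense and in the sense of distributions.
\end{lemma}

\begin{proof}
Let $\gamma:[0,L]\to M$ be a minimizing unit-speed geodesic at time $t$. By \eqref{eq:grf}, the time derivative of its length is at least
\[
 -\frac12\int_0^L\Ric(\gamma',\gamma')-\frac12\,\theta(\gamma')\Big|_0^L .
\]
Apply the second variation formula with a cutoff that equals $1$ except within distance $\sqrt\tau$ of the endpoints. It gives $\int\Ric(\gamma',\gamma')\le C\tau^{-1/2}$; when $L\le2\sqrt\tau$ this is immediate from \eqref{eq:typeI}. The boundary term is $O(\tau^{-1/2})$ by \eqref{eq:basic}. Thus $\partial_td_t\ge-C\tau^{-1/2}$, which is the first claim.

The Chern Laplacian differs from half the Riemannian Laplacian by a drift of size $O(\tau^{-1/2})$. Laplacian comparison therefore gives $\Delta d_t^2\le C(1+d_t/\sqrt\tau)$. Consequently $\sqrt{d_t^2+\tau}$ has Laplacian at most $C\tau^{-1/2}$ and time derivative at least $-C\tau^{-1/2}$. Taking $C_1$ large gives \eqref{eq:b}.
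\end{proof}

\subsection{Holomorphic maps}
We use a special case of Kuhlmann's theorem that semi-proper holomorphic maps have analytic images.

\begin{theorem}[\cite{Ku64}; see also \cite{Wh72}]\label{thm:kuhlmann}
Let $F:X\to M$ be a holomorphic map of complex manifolds. If $F(X)=F(X_0)$ for some compact set $X_0\subset X$, then $F(X)$ is an analytic subset of $M$.
\end{theorem}

We also need the usual bubbling alternative. It remains valid for pluriclosed targets.

\begin{lemma}\label{lem:bubble}
Let $f_i:\B_2\to M$ be holomorphic maps with $\int_{\B_2}f_i^*\omega_0\wedge\omega_E^{n-1}\le C$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item The maps $f_i$ converge locally uniformly on $\B_1$.
\item There are affine maps $a_i:\C\to\C^n$, with $a_i(0)\in\B_{3/2}$ and $a_i'\to0$, such that $f_i\circ a_i$ converges locally uniformly on $\C$ to a nonconstant map that extends holomorphically to $\mathbb P^1$.
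\end{enumerate}
\end{lemma}

\begin{proof}
If $\sup_{\B_1}|df_i|_{g_0}$ is bounded, (1) holds. Otherwise we rescale as in Brody's lemma \cite{Br78}. Let $w_i$ maximize $(\frac32-|w|)|df_i|_{g_0}(w)$ on $\B_{3/2}$, and put $r_i=1/|df_i|_{g_0}(w_i)$. Along a subsequence, $r_i\to0$ and the maps $z\mapsto f_i(w_i+r_iz)$ converge to a nonconstant holomorphic map $h:\C^n\to M$.

Let $\eta\ge0$ be a smooth $(1,1)$-form with $\partial\pp\eta=0$ on a ball. Skoda's Lelong--Jensen formula \cite{Sk82} and Crofton's formula give
\begin{equation}\label{eq:crofton}
 r^{2-2n}\int_{\B_r}\eta\wedge\omega_E^{n-1}
 =c_n\int_{\ell\in\mathbb P^{n-1}}\Bigl(\int_{\ell\cap\B_r}\eta\Bigr)\,d\ell .
\end{equation}
In particular the left side is nondecreasing in $r$. Apply this to $f_i^*\omega_0$ on the ball of radius $1/2$ around $w_i$. It follows that the left side of \eqref{eq:crofton} is bounded independently of $r$ for $\eta=h^*\omega_0$. So $h$ has finite area on almost every line through the origin. It is also nonconstant on almost every such line. On a line with both properties, $h$ extends over infinity, by Bishop's extension theorem \cite{Bi64} applied to its graph.
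\end{proof}

\section{Proof of main theorems}

Throughout this section we fix $x\in M$ and write $Z=Z_x$.

\subsection{The collapsed set}
Let $K_t$ be the closed $g_t$-ball of radius $2C_0\sqrt\tau$ around $x$.

\begin{lemma}\label{lem:nested}
The sets $K_t$ decrease as $t$ increases, and $Z=\bigcap_tK_t$. In particular, $Z$ is compact and connected. For every $R>0$ and every open set $\mathcal U\supset Z$, we have $B_t(x,R\sqrt\tau)\subset\mathcal U$ when $t$ is close to $1$.
\end{lemma}

\begin{proof}
For $s<t$, Lemma \ref{lem:distance} gives
\begin{equation}\label{eq:distortion}
 d_s(x,y)\le d_t(x,y)+C_0(\sqrt{\tau_s}-\sqrt{\tau_t}).
\end{equation}
Hence $K_t\subset K_s$. Letting $t\to1$ in \eqref{eq:distortion} shows that $Z\subset K_s$, and the inclusion $\bigcap K_t\subset Z$ is clear. A decreasing intersection of compact connected sets is compact and connected. Finally, choose $s$ with $K_s\subset\mathcal U$. By \eqref{eq:distortion}, $B_t(x,R\sqrt{\tau_t})\subset K_s$ as soon as $t>s$ and $R\sqrt{\tau_t}\le C_0\sqrt{\tau_s}$.
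\end{proof}

\begin{proposition}\label{prop:regular}
If $Z=\{x\}$, then $\omega_t$ converges smoothly to a Hermitian metric near $x$.
\end{proposition}

\begin{proof}
Take $\mathcal U\ni x$ and $U$ as in Theorem \ref{thm:reg}. By \eqref{eq:basic} and \eqref{eq:poly}, the coefficients of $g$, $g^{-1}$ and $\beta$ grow at most polynomially in $1/\tau$. Thus $U\le C\tau^{-C_2}$ on $\mathcal U$ for some $C_2\ge1$.

Let $t_0<1$ and $\delta=\sqrt{\tau_{t_0}}$. If $t\ge t_0$ and $b(y,t)\le\delta$, then \eqref{eq:b} and \eqref{eq:distortion} give $d_{t_0}(x,y)\le(1+C_1+C_0)\delta$. By Lemma \ref{lem:nested} we may fix $t_0$ so that all such $y$ lie in $\mathcal U$.

Fix $p>2C_2$, and put $\varphi=(\delta-b)_+^p$ and $W(t)=\max_{\mathcal U}\varphi U$ for $t\ge t_0$. By \eqref{eq:b}, $\Box\varphi\le0$ and $|\partial\varphi|^2\le p^2\varphi^{2-2/p}$. At a spatial maximum of $\varphi U$ we have $\varphi\,\partial U=-U\partial\varphi$, and therefore
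\[
 \partial_t(\varphi U)\le\Box(\varphi U)\le2U\frac{|\partial\varphi|^2}{\varphi}
 \le2p^2(\varphi U)^{1-2/p}U^{2/p}.
\]
At a cut point we replace $d_t(x,\cdot)$ by Calabi's upper barrier, as usual. We obtain $\frac{d}{dt}W^{2/p}\le C\tau^{-2C_2/p}$ in the sense of Dini derivatives. The right side is integrable, so $W$ is bounded.

It follows that $U$ is bounded on $B_t(x,\delta/2)$, uniformly for $t\ge t_0$. In particular $g_t\le Cg_0$ on these balls, so they all contain a fixed $g_0$-ball around $x$. Theorem \ref{thm:reg} now applies.
\end{proof}

\subsection{An energy bound for the charts}
We now measure the charts of Lemma \ref{lem:charts} with the fixed metric $\omega_0$. Inequality \eqref{eq:poly} only bounds their energy by a power of $1/\tau$. We show that the energy stays bounded along a sequence of times.

\begin{proposition}\label{prop:energy}
There are times $t_i\to1$ such that
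\[
 \int_{\B_2}\psi_{y,t_i}^*\omega_0\wedge\omega_E^{n-1}\le C\qquad\text{for all $i$ and all }y\in K_{t_i}.
\]
\end{proposition}

\begin{proof}
Fix $t_*<1$, and put $\tau_*=1-t_*$ and $\Lambda=1+\log(1/\tau_*)$. No constant below depends on $t_*$. By \eqref{eq:poly}, the ball $B_{t_*}(x,\sqrt{\tau_*})$ has volume at least $c\tau_*^C$. Approximating its normalized characteristic function, we find a smooth positive function $u_{t_*}$ such that $\nu_{t_*}=u_{t_*}\omega_{t_*}^n$ is a probability measure and
\[
 \log u_{t_*}\le C\Lambda,\qquad\int_M d_{t_*}(x,\cdot)\,d\nu_{t_*}\le2\sqrt{\tau_*}.
\]
For $0\le s\le t_*$ let $\nu_s=u_s\omega_s^n$ solve the conjugate heat equation
\begin{equation}\label{eq:conj}
 \partial_s(u\,\omega^n)=-n\,\ddb(u\,\omega^{n-1}).
\end{equation}
Then $u>0$, and every smooth function $f$ of space and time satisfies
\begin{equation}\label{eq:dual}
 \frac{d}{ds}\int f\,d\nu_s=\int\Box f\,d\nu_s .
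\end{equation}
In particular each $\nu_s$ is a probability measure. Put $\zeta=\partial\log u+\vartheta$, so that $\partial(u\omega^{n-1})=\zeta\wedge u\omega^{n-1}$. For a $(1,0)$-form $a$, Stokes' theorem gives
\begin{equation}\label{eq:parts}
 \int\tr_{\omega_s}(\D a)\,d\nu_s=-2\re\int\langle\zeta,a\rangle\,d\nu_s .
\end{equation}

\medskip\noindent\textbf{Step 1.} We claim that
\begin{equation}\label{eq:fisher}
 \int_0^{t_*}\!\!\int|\zeta|^2\,d\nu_s\,ds\le C\Lambda .
\end{equation}
Let $\mathcal N(s)=\int\log u\,d\nu_s$. Use \eqref{eq:dual}, and \eqref{eq:parts} with $a=\partial\log u$, for which $\D a=2\ddb\log u$. Together with \eqref{eq:basic} they give
\[
 \mathcal N'(s)=\int\bigl(\re\langle\zeta,\zeta-\vartheta\rangle-\partial_sY\bigr)\,d\nu_s
 \ge\frac12\int|\zeta|^2\,d\nu_s-\frac{C}{\tau_s}.
\]
We have $\mathcal N(t_*)\le C\Lambda$ by construction, and $\mathcal N(0)\ge-C$ by Jensen's inequality. Integration proves \eqref{eq:fisher}.

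\medskip\noindent\textbf{Step 2.} For $0\le r\le t_*$ put
\[
 m(r)=\int_r^{t_*}\!\!\int\tr_{\omega_s}\omega_r\,d\nu_s\,ds .
\]
We claim that
\begin{equation}\label{eq:mass}
 m(0)\le C\Lambda .
\end{equation}
Fix $r$. For $s\ge r$ define
\[
 P_s=\int_r^sY_q\,dq,\qquad\alpha_s=\int_r^s\vartheta_q\,dq,\qquad\Psi_s=(s-r)Y_s-P_s .
\]
The function $\Psi$ is the analogue of the quantity $t\dot\phi-\phi$ used for the K\"ahler--Ricci flow \cite{TZ06}. By \eqref{eq:evol},
\begin{gather*}
 \omega_r=\omega_s-(s-r)\kappa-\ddb P_s+\D\alpha_s,\\
 \Box\Psi=(s-r)\bigl(\tr_{\omega_s}\kappa+|\mathsf T|^2\bigr)+\Delta P_s .
\end{gather*}
Hence
\[
 \tr_{\omega_s}\omega_r=n-\Box\Psi+(s-r)|\mathsf T|^2+\tr_{\omega_s}\D\alpha_s .
\]
We integrate this identity against $d\nu_s\,ds$ over $[r,t_*]$. We have $\Psi_r=0$, $|\Psi_{t_*}|\le C\Lambda$ and $\int_0^{t_*}\sup_M|\mathsf T|^2ds\le C\Lambda$. So \eqref{eq:dual}, \eqref{eq:parts} and \eqref{eq:fisher} give
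\[
 m(r)\le C\Lambda+\int_r^{t_*}\!\!\int|\alpha_s|_{g_s}^2\,d\nu_s\,ds .
\]
By \eqref{eq:basic}, $\ii\vartheta_q\wedge\bar\vartheta_q\le C\tau_q^{-1}\omega_q$. Since $\tau_q^{-1/2}$ is integrable on $[0,1)$, the Cauchy--Schwarz inequality yields
\[
 |\alpha_s|^2_{g_s}\le C\Bigl(\int_r^s\tau_q^{-1/2}(\tr_{\omega_s}\omega_q)^{1/2}dq\Bigr)^2
 \le C\int_r^s\tau_q^{-1/2}\tr_{\omega_s}\omega_q\,dq .
\]
After exchanging the order of integration we obtain
\[
 m(r)\le C\Lambda+C\int_r^{t_*}\tau_q^{-1/2}m(q)\,dq .
\]
Gronwall's inequality proves \eqref{eq:mass}.

\medskip\noindent\textbf{Step 3.} We bound $u$ from below near $x$. Since $\Box b\ge0$, the integral $\int b\,d\nu_s$ is nondecreasing in $s$. So \eqref{eq:b} gives $\int d_s(x,\cdot)\,d\nu_s\le C\sqrt{\tau_s}$. Fix $R$ so large that the ball $\Omega_s=B_s(x,R\sqrt{\tau_s})$ has $\nu_s$-measure at least $1/2$, and contains $\psi_{y,s}(\B_3)$ for every $y\in K_s$.

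Suppose $\tau_s\ge4\tau_*$, and let $s'=1-\tau_s/2$. Then $u(y',s')\ge c/\Vol\Omega_{s'}$ for some $y'\in\Omega_{s'}$. In the charts $\psi_{y,s}$, with time reversed and rescaled by $\tau_s$, equation \eqref{eq:conj} is uniformly parabolic with bounded coefficients on the interval $[s,1-\tau_s/4]$. The parabolic Harnack inequality, applied along a chain of boundedly many charts, gives $u(\cdot,s)\ge c\,u(y',s')$ on $\Omega_s$. The volumes of $\Omega_s$ and $\Omega_{s'}$ are comparable, by the equivalence of $g_s$ and $g_{s'}$ and the Bishop--Gromov inequality. Thus $u_s\ge c/\Vol\Omega_s$ on $\Omega_s$.

Now define
\[
 E(s)=\frac{\tau_s}{\Vol\Omega_s}\int_{\Omega_s}(\tr_{\omega_s}\omega_0)\,\omega_s^n .
\]
This function does not depend on $t_*$. The lower bound for $u$ and \eqref{eq:mass} give
\[
 \int_0^{1-4\tau_*}E(s)\,\frac{ds}{1-s}\le C\bigl(1+\log(1/\tau_*)\bigr)
\]
for every $\tau_*<1/4$. Therefore $E(t_i)\le C$ along some sequence $t_i\to1$.

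Finally, let $t=t_i$ and $y\in K_t$. By Lemma \ref{lem:charts}(3) and Bishop--Gromov, the multiplicity of $\psi_{y,t}$ on $\B_2$ is at most $C\tau^n/\Vol\Omega_t$. Using Lemma \ref{lem:charts}(1), we conclude that
\[
 \int_{\B_2}\psi_{y,t}^*\omega_0\wedge\omega_E^{n-1}
 \le C\tau^{1-n}\int_{\B_2}\psi_{y,t}^*\bigl((\tr_{\omega_t}\omega_0)\,\omega_t^n\bigr)\le CE(t)\le C .\qedhere
\]
\end{proof}

\subsection{A length--area estimate}
A limit of maps that are small for $\omega_{t_i}$ is not obviously small for any single metric $\omega_s$, because $\omega_t$ need not converge uniformly. The next lemma shows that it is small on average when $s$ is close to $1$. It is a version of Ahlfors' length--area method.

\begin{lemma}\label{lem:area}
Let $O\subset\C^m$ be open, let $\chi\in C_c^\infty(O)$ be real, and put
\[
 N(\chi)=\int_O\bigl|\ddb(\chi^2)\wedge\omega_E^{m-1}\bigr|+\int_O\ii\partial\chi\wedge\pp\chi\wedge\omega_E^{m-1}.
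\]
Suppose holomorphic maps $f_i:O\to M$ converge locally uniformly to $f$, and $\int\chi^2f_i^*\omega_{t_i}\wedge\omega_E^{m-1}\to0$ for some times $t_i\to1$. Then for every $s<1$,
\[
 \int_O\chi^2f^*\omega_s\wedge\omega_E^{m-1}\le C\sqrt{\tau_s}\,\Bigl(N(\chi)+\int_O\chi^2f^*\omega_0\wedge\omega_E^{m-1}\Bigr),
\]
where $C$ depends only on the flow.
\end{lemma}

\begin{proof}
Put $A_i(s)=\int\chi^2f_i^*\omega_s\wedge\omega_E^{m-1}$ and $N=N(\chi)$. By \eqref{eq:evol} and Stokes' theorem,
\[
 A_i'(s)=\int\Bigl(\chi^2f_i^*\kappa+(Y_s\circ f_i)\,\ddb(\chi^2)
 +4\re\bigl(\chi\,\ii\partial\chi\wedge f_i^*\bar\vartheta_s\bigr)\Bigr)\wedge\omega_E^{m-1}.
\]
We have $\pm\kappa\le C\omega_0$, $|Y_s|\le C\log(1/\tau_s)$ and $\ii\vartheta_s\wedge\bar\vartheta_s\le C\tau_s^{-1}\omega_s$. By the Cauchy--Schwarz inequality,
\begin{align*}
 |A_i'(s)|&\le CA_i(0)+CN\log(1/\tau_s)+C\tau_s^{-1/2}\bigl(NA_i(s)\bigr)^{1/2}\\
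 &\le C\tau_s^{-1/2}\bigl(A_i(s)+A_i(0)+N\bigr).
\end{align*}
Integrating backward from $t_i$ gives $A_i(s)\le CA_i(t_i)+C\sqrt{\tau_s}\,(A_i(0)+N)$ for $s\le t_i$. Now fix $s$ and let $i\to\infty$. The maps are holomorphic, so they converge smoothly on the support of $\chi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}
Lemma \ref{lem:nested} shows that $Z$ is compact and connected, with $d_t$-diameter at most $4C_0\sqrt\tau$. If $\omega_t$ converges to a Hermitian metric near $x$, then $d_t(x,y)$ is bounded away from zero for each $y\ne x$, so $Z=\{x\}$. The converse is Proposition \ref{prop:regular}. This proves (1).

Suppose now that $Z\ne\{x\}$, and let $t_i$ be the times given by Proposition \ref{prop:energy}. By Lemma \ref{lem:charts}(2) and Bishop--Gromov, there is an integer $L$, independent of $i$, and there are points $y_{i1},\dots,y_{iL}\in K_{t_i}$ whose charts $\psi_{ij}=\psi_{y_{ij},t_i}$ satisfy
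\begin{equation}\label{eq:sandwich}
 Z\subset K_{t_i}\subset\bigcup_{j=1}^L\psi_{ij}(\B_{1/2}),\qquad
 \bigcup_{j=1}^L\psi_{ij}(\B_3)\subset B_{t_i}(x,R\sqrt{\tau_{t_i}}).
\end{equation}
By the second inclusion and Lemma \ref{lem:nested},
\begin{equation}\label{eq:limits}
 \text{every limit of points $\psi_{ij}(w_i)$, with $w_i\in\B_3$ and $i\to\infty$, lies in $Z$.}
\end{equation}
We apply Lemma \ref{lem:bubble} to each of the $L$ sequences $(\psi_{ij})_i$ in turn. There are two cases.

\medskip\noindent\textbf{Case I.} For some $j$ the second alternative holds. Then the maps $f_i=\psi_{ij}\circ a_i$ converge on $\C$ to a nonconstant map $f$ that extends to $\mathbb P^1$. Its image is a rational curve, which lies in $Z$ by \eqref{eq:limits}. By Lemma \ref{lem:charts}(1), $f_i^*\omega_{t_i}\to0$ locally uniformly.

Choose a cutoff $0\le\chi\le1$ on $\C$ with compact support, equal to $1$ near the origin, and put $\chi_\lambda(z)=\chi(z/\lambda)$. In complex dimension one, $N(\chi_\lambda)=N(\chi)$. Apply Lemma \ref{lem:area} with $\chi_\lambda$ and let $\lambda\to\infty$. We obtain
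\[
 0\le\int_{\mathbb P^1}f^*(\omega_0+s\kappa)=\int_{\mathbb P^1}f^*\omega_s
 \le C\sqrt{\tau_s}\,\Bigl(N(\chi)+\int_{\mathbb P^1}f^*\omega_0\Bigr).
\]
Letting $s\to1$ gives $\int_{\mathbb P^1}f^*(\omega_0+\kappa)=0$. So the rational curve $f(\mathbb P^1)$ is null.

\medskip\noindent\textbf{Case II.} For every $j$ the maps $\psi_{ij}$ converge locally uniformly on $\B_1$. Let $X$ be the disjoint union of $L$ copies of $\B_1$, and let $X_0\subset X$ be the union of the closed balls of radius $1/2$. The charts define maps $F_i:X\to M$, which converge to a holomorphic map $F$. The first inclusion in \eqref{eq:sandwich} gives $Z\subset F(X_0)$, and \eqref{eq:limits} gives $F(X)\subset Z$. Therefore
\[
 F(X)=F(X_0)=Z,
\]
and $Z$ is analytic by Theorem \ref{thm:kuhlmann}. Since $Z$ is connected and is not a point, all its irreducible components have positive dimension.

Let $V$ be one of them, of dimension $k$. Let $\pi:\widetilde V\to V\subset M$ be a resolution, and fix a Hermitian metric $\varpi$ on $\widetilde V$. We claim that
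\begin{equation}\label{eq:massV}
 \int_{\widetilde V}\pi^*\omega_s\wedge\varpi^{k-1}\longrightarrow0\qquad\text{as }s\to1 .
\end{equation}
Consider the analytic set
\[
 S=\{(w,v)\in X\times\widetilde V:\ F(w)=\pi(v)\}.
\]
Its compact subset $S\cap(X_0\times\widetilde V)$ projects onto $\widetilde V$. Take a resolution of $S$, and cover the preimage of this compact subset by finitely many coordinate balls. We obtain finitely many pairs of holomorphic maps
\[
 p_l:\B_1\to X,\qquad q_l:\B_1\to\widetilde V,\qquad\B_1\subset\C^{m_l},
\]
such that $F\circ p_l=\pi\circ q_l$ and the sets $q_l(\B_{1/2})$ cover $\widetilde V$. We discard the pairs with $m_l<k$, whose images have measure zero.

The maps $F_i\circ p_l$ converge to $\pi\circ q_l$, and $(F_i\circ p_l)^*\omega_{t_i}\to0$ locally uniformly by Lemma \ref{lem:charts}(1). Also $q_l^*\varpi\le C\omega_E$ on $\B_{3/4}$. Lemma \ref{lem:area} therefore gives
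\begin{equation}\label{eq:upstairs}
 \int_{\B_{3/4}}q_l^*\bigl(\pi^*\omega_s\wedge\varpi^{k-1}\bigr)\wedge\omega_E^{m_l-k}
 \le C\int_{\B_{3/4}}(\pi\circ q_l)^*\omega_s\wedge\omega_E^{m_l-1}\le C\sqrt{\tau_s}.
\end{equation}
By Fubini's theorem, the left side of \eqref{eq:upstairs} equals $\int_{\widetilde V}h_l\,\pi^*\omega_s\wedge\varpi^{k-1}$, where
\[
 h_l(v)=\int_{q_l^{-1}(v)\cap\B_{3/4}}\omega_E^{m_l-k}.
\]
Almost every $v$ is a regular value of every $q_l$. For such $v$, some fiber $q_l^{-1}(v)$ is a closed complex submanifold of $\B_1$, of dimension $m_l-k$, that meets $\B_{1/2}$. Lelong's lower bound for the volume of analytic sets gives $h_l(v)\ge c$ for that $l$. Thus $\sum_lh_l\ge c$ almost everywhere, and summing \eqref{eq:upstairs} over $l$ proves \eqref{eq:massV}.

The forms $\pi^*\omega_s$ are semipositive, so \eqref{eq:massV} says that they tend to zero in $L^1(\widetilde V)$. They lie in the Aeppli classes $\pi^*[\omega_0+s\kappa]$. Hence $\pi^*(\omega_0+\kappa)$ pairs to zero with every smooth closed $(k-1,k-1)$-form on $\widetilde V$. Aeppli and Bott--Chern cohomology are dual under this pairing \cite{An14}, so $\pi^*[\omega_0+\kappa]=0$. Thus $V$ is null, and (2) is proved. \qed

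\subsection{Proof of Theorem \ref{thm:time} and Corollary \ref{cor:c1}}
If $Z_x=\{x\}$ for every $x$, then by Theorem \ref{thm:structure}(1) the flow converges smoothly on $M$ to a pluriclosed metric. It could then be continued past $T$, contrary to maximality. So Theorem \ref{thm:structure}(2) provides a null subvariety $V$, of dimension $k>0$, with a resolution $\pi:\widetilde V\to V$ such that $\pi^*[\omega_0+\kappa]=0$.

Suppose $T<\tau^*$. The classes of pluriclosed metrics form a convex cone, so $[\omega_0+\kappa]$ contains a pluriclosed metric $\widehat\omega$. Then $\pi^*\widehat\omega=\D a$ for some $(1,0)$-form $a$ on $\widetilde V$. Lemma \ref{lem:volume} with $\gamma=0$ gives
\[
 0\ge\int_{\widetilde V}\pi^*\widehat\omega^k=\int_V\widehat\omega^k>0,
\]
a contradiction. Hence $T=\tau^*$, which proves Theorem \ref{thm:time}.

Finally, $\pi^*\omega_0=-\pi^*\kappa+\D a'$ for some $a'$. Lemma \ref{lem:volume} with $\gamma=-\pi^*\kappa$ gives
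\[
 \int_Vc_1(M)^k\ge\int_V\omega_0^k>0,
\]
which proves Corollary \ref{cor:c1}. \qed

\end{document}
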